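\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage,enumerate,hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\D}{\mathrm D}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Asym}{\mathtt{Asym}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{Rem}{Remark}

\begin{document}

\title{Noncommutative dendrices, characters, and Jiang--Su absorption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A noncommutative dendrex is the universal $C^*$-algebra generated by a partition of unity indexed by the edges of a tree. We show that a unital $C^*$-algebra has no characters precisely when its finite tensor powers contain partitions of unity of every shape with full leaves. By grafting such partitions we embed the Jiang--Su algebra $\cZ$ unitally in the infinite tensor power of any unital $C^*$-algebra without characters. It follows that a separable $C^*$-algebra absorbs $\cZ$ if and only if its central sequence algebra has no characters. This answers questions of Dadarlat--Toms and Kirchberg--R{\o}rdam. We then prove that $\cZ$ can replace the compact operators in stable homotopy theory. The suspension of a separable $\cZ$-stable algebra is shape equivalent to its stabilization, and every homology theory is Bott periodic on such algebras.
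\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Tensorial absorption of the Jiang--Su algebra $\cZ$ \cite{JS} is the central regularity property in the structure theory of $C^*$-algebras. It is the analogue of McDuff's property for $\mathrm{II}_1$ factors. A $\mathrm{II}_1$ factor with separable predual has that property as soon as its central sequence algebra is noncommutative \cite{McD}, and one would like an equally weak test for $\cZ$-stability. Since $\cZ$ has no characters, a character is an evident obstruction. The following two questions ask whether it is the only one.

\begin{enumerate}[(i)]
\item (Dadarlat--Toms \cite{DT}) Does $\cZ$ embed unitally in the infinite tensor power of every unital $C^*$-algebra without characters?
\item (Kirchberg--R{\o}rdam \cite{KR1,KR2}) Is a separable $C^*$-algebra $A$ $\cZ$-stable whenever its central sequence algebra $F(A)$ has no characters?
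\end{enumerate}

We phrase part of our argument in terms of trees. Mahanta \cite{Mah} attached to each rooted tree $T$ a {\em noncommutative dendrex} $\D(T)$, building on Cuntz's noncommutative simplicial complexes \cite{Cun}. It is generated by a partition of unity indexed by the edges of $T$, in which different branches are orthogonal. We use these algebras as test objects for tensor powers. Write $\cK$ for the compact operators and $SA=C_0(\RR)\otimes A$. Our results are the following.

\begin{enumerate}
\item A unital $C^*$-algebra has no characters if and only if every dendrex maps to one of its finite tensor powers with all leaves full (Theorem \ref{trees}).
\item Questions (i) and (ii) have affirmative answers, with no assumption of simplicity, nuclearity or exactness (Theorems \ref{powers} and \ref{central}).
\item If $A$ is separable and $\cZ$-stable, then $SA\to SA\otimes\cK$ is invertible in the asymptotic homotopy category, and $A\to A\otimes\cK$ is inverted by every homology theory (Theorem \ref{stab}).
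\end{enumerate}

Dadarlat and Toms answered (i) when the tensor power contains a unital subhomogeneous algebra without characters \cite{DT}. Kirchberg and R{\o}rdam obtained $\cZ$-stability from comparison and divisibility hypotheses on $F(A)$ \cite{KR1}. From the absence of characters alone they derived weaker properties, such as corona factorization \cite{KR2}. The recent preprint \cite{OAI} deduces $\cZ$-stability from regularity of the Cuntz semigroup for nuclear algebras. The difficulty in (i) is that an algebra without characters need not contain even two orthogonal full elements \cite{RR}.

We overcome this by a general position argument. A generic tensor is nonscalar in every irreducible representation, because the number of conditions grows exponentially with the number of factors while the number of parameters grows linearly. Three shapes of trees then organize the proof.

\begin{table}[h]
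\centering
\caption{Trees and their partitions of unity}
\begin{tabular}{|l|l|l|}
\hline
{\bf Tree} & {\bf Partition of unity} & {\bf Role} \\ \hline
linear & no orthogonality & available in any algebra \\ \hline
corolla & orthogonal leaves & gives a full square-zero element \\ \hline
comb & iterated graft of corollas & gives a dimension drop algebra \\ \hline
\end{tabular}
\end{table}

\subsection{Homology theories}
Bott periodicity holds for homology theories that are stable under tensoring with $\cK$, since these factor through Kasparov's $KK$-theory \cite{Hig}. In \cite{MahColoc} stabilization by $\cK$ and stabilization by $\cZ$ were introduced side by side, as two ways of passing from noncommutative stable homotopy to a bivariant theory. Result (3) shows that a homology theory is stable in one sense if and only if it is stable in the other. Earlier results in this direction concern $\mathcal O_\infty$-stable algebras \cite{MahSSA} and the homotopy groups of unitary groups \cite{Jia}. Combining (2) and (3), we find that characters are also the only obstruction for infinite tensor powers to be stable up to shape after suspension (Corollary \ref{both}).

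\begin{Rem}
From \cite{Mah} we take the definition of the dendrices. Its model structure is not needed. Lemma \ref{diag} is a known device for combining commuting order zero maps (cf. \cite{KR1}). The exchange of multiplicities in \eqref{chain} is adapted from the corona factorization argument of \cite{KR2}.
\end{Rem}

\begin{Rem}
We know of no earlier answer to (i) or (ii), although the subject is moving quickly. The proof of result (3) is independent of both questions.
\end{Rem}

\smallskip
\noindent
{\bf Notations and conventions:} All $C^*$-algebras are nonzero. The symbol $\otimes$ denotes the maximal tensor product, and $B^{\otimes\infty}$ is the inductive limit of the powers $B^{\otimes r}$ of a unital algebra $B$. An element is {\em full} if it lies in no proper closed ideal, or equivalently if no irreducible representation annihilates it. Tensor products of full elements are full. For a fixed free ultrafilter $\omega$ we put $F(A)=(A_\omega\cap A')/\mathrm{Ann}(A,A_\omega)$, as in \cite{Kir}. We write $Z_{p,q}$ for the algebra of continuous functions $f:[0,1]\to M_p\otimes M_q$ with $f(0)\in M_p\otimes1$ and $f(1)\in1\otimes M_q$.

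\section{Noncommutative dendrices}

We recall the construction of \cite{Mah} and the facts about $C^*$-algebras that will be used. A {\em tree} is a finite rooted tree with outer edges, namely a root and some leaves, in which every vertex has an incoming edge. A set of edges {\em lies on a path} if it is contained in the path from some leaf to the root.

\begin{defn}
The {\em noncommutative dendrex} $\D(T)$ is the universal unital $C^*$-algebra generated by elements $q_e$, one for each edge of $T$, such that
\begin{enumerate}
\item $q_e\geqslant0$ and $\sum_eq_e=1$;
\item $q_{e_1}\cdots q_{e_n}=0$ unless $\{e_1,\dots,e_n\}$ lies on a path.
\end{enumerate}
A {\em $T$-partition} in a unital $C^*$-algebra $A$ is a unital $*$-homomorphism $\D(T)\to A$, which we identify with the family of images of the $q_e$. We call it {\em full} if $q_l$ is full in $A$ for every leaf $l$.
\end{defn}

\begin{ex}
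For a linear tree relation (2) is empty. The {\em corolla} $C_m$ has one vertex and $m$ leaves. A $C_m$-partition amounts to $m$ pairwise orthogonal positive contractions, the root being assigned $1$ minus their sum. In any $T$-partition distinct leaves are orthogonal.
\end{ex}

\subsection{Grafting}
If $l$ is a leaf of $T$, then $T\circ_lT'$ denotes the tree obtained by identifying $l$ with the root of $T'$. Grafting of trees corresponds to the tensor product of algebras.

\begin{lem}\label{graft}
Let $(q_e)$ be a $T$-partition in $A$ and $(q'_f)$ a $T'$-partition in $A'$. Then the elements $q_e\otimes1$ for $e\neq l$, together with the elements $q_l\otimes q'_f$, form a $T\circ_lT'$-partition in $A\otimes A'$. It is full if the given partitions are full.
\end{lem}

\begin{proof}
The elements are positive and their sum is $1$. A word in them is an elementary tensor. Its first factor is the word in $(q_e)$ obtained by replacing each edge of $T'$ by $l$. Its second factor is the subword in the edges of $T'$. If both factors are nonzero, then each set of edges lies on a path in its own tree, and the first path contains $l$ whenever an edge of $T'$ occurs. Hence all the edges lie on a path in $T\circ_lT'$. The last assertion holds because tensor products of full elements are full.
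\end{proof}

\subsection{Commuting factors and comparison}
Let $B$ be unital and let $\pi$ be an irreducible representation of $B^{\otimes r}$ on $\mathcal H$. Its restrictions $\pi_1,\dots,\pi_r$ to the tensor factors generate commuting factors $N_j=\pi_j(B)''$, since the centre of $N_j$ commutes with the range of $\pi$. By a lemma of Murray and von Neumann \cite{MvN}, multiplication is injective on the algebraic tensor product of a factor and its commutant. By induction we obtain the following.

\begin{lem}\label{mvn}
The multiplication map $N_1\odot\cdots\odot N_r\to\mathcal B(\mathcal H)$ on the algebraic tensor product is injective.
\end{lem}

For positive elements we write $a\precsim b$ if $v_nbv_n^*\to a$ for some sequence $(v_n)$, and we write $[a]$ for the class of $a$ in the Cuntz semigroup. Orthogonal elements satisfy $[a+b]=[a]+[b]$. If $b$ is full in a unital algebra, then $[1]\leqslant L[b]$ for some integer $L$. The class $[a\otimes b]$ is additive and order preserving in each of $[a]$ and $[b]$.

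We shall use the following published results about $\cZ$.

\begin{enumerate}[(Z1)]
\item \cite[Proposition 5.1]{RW}. Let $b_1,b_2$ be orthogonal, equivalent positive contractions in a unital algebra $A$. If $1-b_1-b_2\precsim(b_1-\varepsilon)_+$ for some $\varepsilon>0$, then there is a unital $*$-homomorphism $Z_{2,3}\to A$.
\item \cite{DT}. The algebra $Z_{2,3}^{\otimes\infty}$ is $\cZ$-stable. In particular it contains $\cZ$ unitally.
\item \cite{Kir,TW}, see also \cite{KR1}. A separable algebra $A$ is $\cZ$-stable if and only if there is a unital $*$-homomorphism $\cZ\to F(A)$.
\item \cite[Corollary 1.13]{Kir}. If $A$ is separable and $B\subset F(A)$ is a separable unital subalgebra, then there is a unital $*$-homomorphism $B^{\otimes\infty}\to F(A)$.
\item \cite{JS,DW,RW}. We have $\cZ\otimes\cZ\cong\cZ$, every unital endomorphism of $\cZ$ is homotopic to the identity, and $\CC\to\cZ$ is a $KK$-equivalence. The algebra $Z_{2^\infty,3^\infty}$ embeds unitally in $\cZ$.
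\end{enumerate}

\section{Full partitions in tensor powers}

Let $B$ be a unital $C^*$-algebra without characters. The first step is to find one element of a tensor power that witnesses this in all representations at once.

\begin{prop}\label{generic}
There are an integer $r$ and a self-adjoint $x\in B^{\otimes r}$ such that $\pi(x)$ is not a scalar for any irreducible representation $\pi$ of $B^{\otimes r}$.
\end{prop}

\begin{proof}
The commutators generate $B$ as an ideal, so finitely many of them do. Hence there is a real subspace $V$ of self-adjoint elements of $B$, of finite dimension $d$ and containing $1$, whose image in every nonzero unital representation is noncommutative. In particular each such image has dimension at least $2$. Choose $r$ with
$$2^r-1>2(d-1)r.$$

Let $\Lambda$ be the set of surjective linear maps $\ell:V\to\RR^2$ with $\ell(1)=(1,0)$. It is an open subset of an affine space of dimension $2(d-1)$. For $\boldsymbol\ell=(\ell_1,\dots,\ell_r)\in\Lambda^r$ consider the surjection
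$$Q_{\boldsymbol\ell}:V^{\otimes r}\xrightarrow{\ \ell_1\otimes\cdots\otimes\ell_r\ }(\RR^2)^{\otimes r}\longrightarrow(\RR^2)^{\otimes r}/\RR\,(1,0)^{\otimes r},$$
where the tensor products are over $\RR$. The kernels of these maps form a smooth vector bundle over $\Lambda^r$. Its total space has dimension
$$2(d-1)r+d^r-(2^r-1)<d^r,$$
so its image in $V^{\otimes r}$ has measure zero. Choose $x\in V^{\otimes r}$ outside this image. Then $Q_{\boldsymbol\ell}(x)\neq0$ for all $\boldsymbol\ell\in\Lambda^r$, and $x$ defines a self-adjoint element of $B^{\otimes r}$.

Suppose that $\pi$ is irreducible and $\pi(x)=\lambda1$, where $\lambda\in\RR$. The real tensor product of the self-adjoint parts of the $N_j$ embeds in $N_1\odot\cdots\odot N_r$. So Lemma \ref{mvn} gives
$$(\pi_1\otimes\cdots\otimes\pi_r)(x)=\lambda\,1\otimes\cdots\otimes1\quad\text{in }\pi_1(V)\otimes_\RR\cdots\otimes_\RR\pi_r(V).$$
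Each $\pi_j(V)$ has dimension at least $2$. It therefore admits a linear surjection $\mu_j$ onto $\RR^2$ with $\mu_j(1)=(1,0)$. For $\ell_j=\mu_j\circ\pi_j|_V$ we get $Q_{\boldsymbol\ell}(x)=0$, a contradiction.
\end{proof}

\subsection{Corollas}
We have no control over the position of the spectrum of $\pi(x)$. Adding many commuting copies of $x$ spreads the spectrum over a long interval with bounded gaps. Periodic functions then detect it wherever it lies.

\begin{prop}\label{corolla}
For every $m$ some finite tensor power of $B$ contains a full $C_m$-partition.
\end{prop}

\begin{proof}
Let $x\in B_0=B^{\otimes r}$ be as in Proposition \ref{generic}, scaled so that $\|x\|\leqslant1/2$. For $\lambda\in\RR$ put $\nu(\lambda)=\inf_\rho\|\rho(x)-\lambda\|$, where $\rho$ runs through the nonzero unital representations of $B_0$. The element $x-\lambda$ is full, so $1$ is a finite sum $\sum a_i(x-\lambda)b_i$. This shows that $\nu(\lambda)>0$. The function $\nu$ is $1$-Lipschitz and tends to infinity with $|\lambda|$, so it has a minimum $\delta>0$. Thus the spectrum of every $\rho(x)$ has diameter between $\delta$ and $1$.

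Choose $s$ with $s\delta\geqslant2m+2$. Let $X\in B_0^{\otimes s}$ be the sum of the copies of $x$ in the $s$ tensor factors. Let $\pi$ be an irreducible representation of $B_0^{\otimes s}$, and let $\alpha_j<\beta_j$ be the extreme points of the spectrum of $\pi_j(x)$. By Lemma \ref{mvn} a product of nonzero spectral projections of $\pi_1(x),\dots,\pi_s(x)$ is nonzero. Hence the spectrum of $\pi(X)$ contains the numbers
$$\lambda_i=\sum_{j\leqslant i}\beta_j+\sum_{j>i}\alpha_j,\qquad0\leqslant i\leqslant s.$$
They increase in steps of length at most $1$, and $\lambda_s-\lambda_0\geqslant2m+2$. They therefore meet each of the disjoint open sets
$$U_k=(2k-2,2k)+2m\ZZ,\qquad1\leqslant k\leqslant m.$$
Choose continuous functions $f_k:\RR\to[0,1]$ that are nonzero exactly on $U_k$. The elements $f_k(X)$ are pairwise orthogonal, and no irreducible representation annihilates any of them.
\end{proof}

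\begin{thm}\label{trees}
A unital $C^*$-algebra $B$ has no characters if and only if for every tree $T$ some finite tensor power of $B$ contains a full $T$-partition.
\end{thm}

\begin{proof}
Every tree with a vertex is obtained by grafting corollas, and the tree with one edge is carried by the unit. So one direction follows from Proposition \ref{corolla} and Lemma \ref{graft}. Conversely, a character of $B$ induces a character of each tensor power, and this annihilates one of any two orthogonal elements.
\end{proof}

\subsection{Square-zero elements}
The leaves of a corolla keep noncommuting elements apart, which allows us to add them.

\begin{prop}\label{square}
If $B$ is unital and has no characters, then some finite tensor power of $B$ contains a full contraction $y$ with $y^2=0$.
\end{prop}

\begin{proof}
Let $\pi$ be an irreducible representation of $B$. Since $\pi$ is not a character, there is a self-adjoint $a\in B$ such that $\pi(a)$ is not scalar. Choose positive functions $f,g$ with $fg=0$ such that $\pi(f(a))$ and $\pi(g(a))$ are nonzero. By irreducibility there is $b\in B$ with $\pi(f(a)bg(a))\neq0$, and $f(a)bg(a)$ has square zero. Hence the square-zero elements generate $B$ as an ideal, and so do finitely many of them, say $y_1,\dots,y_m$.

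Let $z_1,\dots,z_m$ be the leaves of a full $C_m$-partition in a tensor power of $B$, and put $y=\sum_iy_i\otimes z_i$. Then $y^2=\sum_iy_i^2\otimes z_i^2=0$. The ideal generated by $y$ contains $y(1\otimes z_i)=y_i\otimes z_i^2$. Since $z_i^2$ is full, it contains every $y_i\otimes1$, and hence the unit. Finally we rescale $y$.
\end{proof}

\section{The comb and Jiang--Su absorption}

Let
$$P=\{f\in C([0,1],M_2)\,|\,f(0)\in\CC1\},$$
and let $\iota\in P$ be the central element $\iota(t)=t$. The algebra $P$ is the universal unital $C^*$-algebra generated by a contraction with square zero, namely $\iota e_{12}$ \cite{Lor}. A unital $*$-homomorphism out of $P$ gives a partial copy of $M_2$, whose defect is the image of $1-\iota$. Commuting copies can be combined so that their defects multiply.

\begin{lem}\label{diag}
For every $k\geqslant1$ there is a unital $*$-homomorphism $\Delta_k:P\to P^{\otimes k}$ such that $\Delta_k(1-\iota)=(1-\iota)^{\otimes k}$.
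\end{lem}

\begin{proof}
The algebra $P\otimes P$ consists of the continuous functions $G:[0,1]^2\to M_2\otimes M_2$ with $G(s,0)\in M_2\otimes1$ and $G(0,t)\in1\otimes M_2$. Let $(w_\theta)_{\theta\in[0,1]}$ be a path of unitaries from $1$ to the flip. Put
$$\Delta_2(f)(s,t)=w_\theta\big(f(s+t-st)\otimes1\big)w_\theta^*,\qquad\theta=\frac t{s+t}.$$
This function extends continuously to $(0,0)$ because $f(0)$ is scalar, and it satisfies the boundary conditions. Moreover $1-(s+t-st)=(1-s)(1-t)$. Now set $\Delta_1=\id$ and $\Delta_k=(\Delta_{k-1}\otimes\id)\circ\Delta_2$.
\end{proof}

The {\em comb} with $k$ teeth is obtained from $k$ copies of $C_2$ by grafting each copy onto the second leaf of the previous one. In the next proof its teeth provide $k$ orthogonal places, each of which absorbs a piece of the defect.

\begin{prop}\label{drop}
If a unital $C^*$-algebra $A$ contains a full contraction $y$ with $y^2=0$, then there is a unital $*$-homomorphism from $Z_{2,3}$ to a finite tensor power of $A$.
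\end{prop}

\begin{proof}
Let $\kappa:P\to A$ be the unital $*$-homomorphism with $\kappa(\iota e_{12})=y$. Then $\kappa(\iota e_{11})$ and $\kappa(\iota)$ are full. Since $A$ is unital, $g=\kappa((\iota-\eta)_+)$ is full for some $\eta\in(0,1)$. Put $\beta(t)=\min(1,t/\eta)$ and $r=\kappa(1-\beta)$. Then $gr=0$, so $g$ and $r$ are the leaves of a $C_2$-partition. Both are images of central elements of $P$.

We fix three integers in turn. Choose $L$ with $[1]\leqslant L[g]$. Next choose $l$ with $2^l\geqslant2L$, and put $h=\kappa(\iota e_{11})^{\otimes l}\in A^{\otimes l}$. The $2^l$ elements $\kappa(\iota e_{i_1i_1})\otimes\cdots\otimes\kappa(\iota e_{i_li_l})$ are pairwise orthogonal and equivalent to $h$. Finally, since $h$ is full, we can choose $k$ such that
\begin{equation}\label{mult}
2L[h]\leqslant[1]\leqslant k[h].
\end{equation}

By Lemma \ref{graft} the comb with $k$ teeth has a partition in $A^{\otimes k}$ whose leaves are
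$$p_j=r^{\otimes(j-1)}\otimes g\otimes1^{\otimes(k-j)}\quad(1\leqslant j\leqslant k),\qquad d=r^{\otimes k}.$$
These elements are pairwise orthogonal. Since $d\leqslant r^{\otimes(j-1)}\otimes1^{\otimes(k-j+1)}$ and $[1]\leqslant L[g]$, we have $[d]\leqslant L[p_j]$ for every $j$.

Let $\beta^*:P\to P$ be composition with $\beta$, and define
$$\Phi=(\kappa\circ\beta^*)^{\otimes k}\circ\Delta_k:P\to A^{\otimes k}.$$
Put $c_i=\Phi(\iota e_{ii})$ for $i=1,2$. These are orthogonal, equivalent positive contractions, and $1-c_1-c_2=\Phi(1-\iota)=d$. The range of $\Phi$ lies in the range of $\kappa^{\otimes k}$, so it commutes with each $p_j$. From $p_jd=0$ we get $p_j=p_jc_1+p_jc_2$. The two summands are orthogonal and equivalent, whence
\begin{equation}\label{tooth}
[d]\leqslant L[p_j]=2L[p_jc_1].
\end{equation}
We also have $p_jc_1^2=p_jc_1(c_1+c_2)=p_jc_1$. So $p=\sum_jp_jc_1$ satisfies $pc_1=p$, and therefore $p\precsim(c_1-\frac12)_+$.

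We now work in $A^{\otimes k}\otimes A^{\otimes l}$. By \eqref{mult}, \eqref{tooth} and the orthogonality of the $p_j$,
\begin{equation}\label{chain}
\begin{aligned}
[d\otimes1]\leqslant k[d\otimes h]&\leqslant\sum_{j=1}^k2L[p_jc_1\otimes h]\leqslant\sum_{j=1}^k[p_jc_1\otimes1]\\
&=[p\otimes1]\leqslant[(c_1-\tfrac12)_+\otimes1].
\end{aligned}
\end{equation}
Thus (Z1) applies to $b_i=c_i\otimes1$.
\end{proof}

\begin{thm}\label{powers}
For a unital $C^*$-algebra $B$ the following are equivalent:
\begin{enumerate}
\item $B$ has no characters;
\item there is a unital $*$-homomorphism $Z_{2,3}\to B^{\otimes N}$ for some $N$;
\item $\cZ$ embeds unitally in $B^{\otimes\infty}$.
\end{enumerate}
If $B$ is separable, then they are also equivalent to the $\cZ$-stability of $B^{\otimes\infty}$, and to that of the infinite minimal tensor power of $B$.
\end{thm}

\begin{proof}
Propositions \ref{square} and \ref{drop} show that (1) implies (2). Given (2), we obtain a unital $*$-homomorphism $Z_{2,3}^{\otimes\infty}\to B^{\otimes\infty}$. Then (3) follows from (Z2) and the simplicity of $\cZ$.

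Assume (3), and let $A$ be either of the two infinite tensor powers. For each $n$ the factors beyond the $n$-th contain a unital copy of $\cZ$, which commutes with the first $n$ factors. These copies define a unital $*$-homomorphism $\cZ\to F(A)$. If $B$ is separable, then $A$ is $\cZ$-stable by (Z3).

Finally, a character of $B$ induces a character of both infinite tensor powers. Neither can then contain $\cZ$ unitally, so neither is $\cZ$-stable.
\end{proof}

\begin{thm}\label{central}
A separable $C^*$-algebra $A$ is $\cZ$-stable if and only if $F(A)$ has no characters.
\end{thm}

\begin{proof}
If $A$ is $\cZ$-stable, then $F(A)$ contains $\cZ$ unitally by (Z3), so it has no characters. Conversely, suppose that $F(A)$ has no characters. Then its unit is a finite sum $\sum a_i[x_i,y_i]b_i$. The elements in this sum generate a separable unital subalgebra $B$ without characters. Theorem \ref{powers} and (Z4) give unital $*$-homomorphisms $\cZ\to B^{\otimes\infty}\to F(A)$, and we conclude by (Z3).
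\end{proof}

\subsection{Stabilization without compact operators}
All algebras in this subsection are separable. Put $S=C_0(\RR)$. Let $e_{ij}$, for $i,j\geqslant0$, be matrix units of $\cK$, and let $k_A:A\to A\otimes\cK$ be the map $a\mapsto a\otimes e_{00}$.

We write $\Asym$ for the Connes--Higson category of homotopy classes $[[A',A]]$ of asymptotic morphisms \cite{CH}. The maximal tensor product is functorial on it. Two algebras are isomorphic in $\Asym$ if and only if they are shape equivalent \cite{Dad}, and $E$-theory is given by $E(A',A)=[[SA',SA\otimes\cK]]$.

\begin{defn}
A {\em homology theory} is a sequence $(G_n)_{n\in\ZZ}$ of homotopy invariant functors from separable $C^*$-algebras to abelian groups, with natural long exact sequences for extensions that have a completely positive contractive section. No stability or continuity is assumed.
\end{defn}

\begin{lem}\label{formal}
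Let $H$ be a homotopy invariant functor from separable $C^*$-algebras to any category. Suppose that the maps $H(k_A)$ have left inverses $\lambda_A$ that are natural in $A$. Then every $H(k_A)$ is invertible.
\end{lem}

\begin{proof}
The maps $k_A\otimes\id_\cK$ and $k_{A\otimes\cK}$ are homotopic, because the isometries $\ell^2\to\ell^2\otimes\ell^2$ form a path connected space in the strong topology. Naturality of $\lambda$ with respect to $k_A$ now gives
$$H(k_A)\circ\lambda_A=\lambda_{A\otimes\cK}\circ H(k_A\otimes\id_\cK)=\lambda_{A\otimes\cK}\circ H(k_{A\otimes\cK})=\id.\qedhere$$
\end{proof}

\begin{thm}\label{stab}
Let $A$ be a separable $\cZ$-stable $C^*$-algebra.
\begin{enumerate}
\item The map $k_{SA}$ is invertible in $\Asym$. Hence $SA$ is shape equivalent to $SA\otimes\cK$, and $E(A',A)\cong[[SA',SA]]$ for every separable $A'$.
\item For every homology theory $G$ the map $G_n(k_A)$ is an isomorphism, and $G_n(A)\cong G_{n+2}(A)$ for all $n\in\ZZ$.
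\end{enumerate}
Moreover, a homology theory inverts the maps $k_{A'}$ for all $A'$ if and only if it inverts the maps $A'\to A'\otimes\cZ$ for all $A'$.
\end{thm}

\begin{proof}
Proposition \ref{asym} in the appendix provides an asymptotic morphism $\psi$ from $S\otimes\cK$ to $S\otimes\cZ$ such that $\psi\circ k_S$ is homotopic to $f\mapsto f\otimes1$. By (Z5) there is an isomorphism $\theta:\cZ\otimes\cZ\to\cZ$, and $z\mapsto\theta(1\otimes z)$ is homotopic to the identity.

For (1) consider the functor $H(A')=A'\otimes S\otimes\cZ$ with values in $\Asym$. After reordering the tensor factors, the composite
$$A'\otimes S\otimes\cK\otimes\cZ\xrightarrow{\ \id\otimes\psi\otimes\id\ }A'\otimes S\otimes\cZ\otimes\cZ\xrightarrow{\ \id\otimes\theta\ }A'\otimes S\otimes\cZ$$
is a natural left inverse of $H(k_{A'})$. Lemma \ref{formal} and the isomorphism $A\cong A\otimes\cZ$ prove (1).

For (2) let $W$ be the algebra of pairs $(\xi,a)$ such that $a\in S\otimes\cK$ and $\xi\in C_b([1,\infty),S\otimes\cZ)$ represents $\psi(a)$. It is a separable extension
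$$0\to C_0([1,\infty),S\otimes\cZ)\to W\overset{\pi}{\to}S\otimes\cK\to0.$$
The ideal is contractible, and the extension has a completely positive contractive section by the Choi--Effros theorem. So $G_n$ inverts the tensor product of $\pi$ with any separable algebra. Let $\varepsilon:W\to S\otimes\cZ$ send $(\xi,a)$ to $\xi(1)$. By Proposition \ref{asym}, the map $k_S$ lifts to a $*$-homomorphism $S\to W$ whose composite with $\varepsilon$ is homotopic to $f\mapsto f\otimes1$. We may therefore repeat the argument for $H(A')=G_n(A'\otimes S\otimes\cZ)$, with $\varepsilon_*\pi_*^{-1}$ in place of $\psi$. It shows that $G_n(k_{SA})$ is invertible. Since $G_{n+1}(A')\cong G_n(SA')$ naturally, $G_n(k_A)$ is invertible for all $n$.

A homotopy invariant, split exact functor that inverts all maps $k_{A'}$ factors through $KK$ \cite{Hig}. This applies to $G_n(-\otimes\cK)$ and gives the periodicity. Together with (Z5) it also shows that a homology theory inverting all $k_{A'}$ inverts all maps $A'\to A'\otimes\cZ$. The converse follows by applying (2) to $A'\otimes\cZ$.
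\end{proof}

\begin{cor}\label{both}
Let $B$ be unital and separable, and put $A=B^{\otimes\infty}$. Then $k_{SA}$ is invertible in $\Asym$ if and only if $B$ has no characters.
\end{cor}

\begin{proof}
One direction follows from Theorems \ref{powers} and \ref{stab}. If $B$ has a character, then $k_S$ is a retract of $k_{SA}$. But $k_S$ has no left inverse. Indeed, $S\otimes\cK$ has no nonzero commutative quotient, so every asymptotic morphism from it to $S$ is zero, whereas $K_1(S)\neq0$.
\end{proof}

\begin{rem}
The suspension in Theorem \ref{stab}(1) cannot be omitted. An asymptotic morphism from $\cZ\otimes\cK$ to $\cZ$ sends $1\otimes e_{00}$ to a projection with arbitrarily many orthogonal copies. The faithful trace of $\cZ$ forces this projection to vanish.
\end{rem}

\section{Prospects: group algebras and varying factors}

The hypothesis of Theorem \ref{powers} is often easy to verify. We give one instance and indicate a limitation.

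\begin{cor}
Let $\Gamma$ be a countable group. Then $C^*_r(\bigoplus_{\mathbb N}\Gamma)$ is $\cZ$-stable if and only if $\Gamma$ is not amenable.
\end{cor}

\begin{proof}
This algebra is the infinite minimal tensor power of $C^*_r(\Gamma)$, and $C^*_r(\Gamma)$ has a character if and only if $\Gamma$ is amenable.
\end{proof}

\begin{rem}
Let $B_1,B_2,\dots$ be separable unital algebras, all of which receive a unital $*$-homomorphism from one algebra without characters. The proof of Theorem \ref{powers} shows that $\bigotimes_jB_j$ is $\cZ$-stable. Some uniformity is necessary, by examples of Robert and R{\o}rdam \cite{RR}. We do not know the optimal condition. To find it one would need a quantitative form of Proposition \ref{generic}, with a lower bound for the constant $\delta$ in Proposition \ref{corolla}.
\end{rem}

\section{Appendix: An asymptotic morphism from $S\otimes\cK$ to $S\otimes\cZ$}

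For $p=2,3$ let $M_{p^\infty}=M_p^{\otimes\infty}$. Its diagonal consists of the continuous functions on the boundary of the $p$-ary tree. Put $x_p=\sum_{k\geqslant1}p^{-k}d_k$, where $d_k$ is the matrix $\mathrm{diag}(0,\dots,p-1)$ in the $k$-th factor. Addition of $p^{-k}$ modulo $1$ permutes the first $k$ digits of a $p$-ary expansion. It is therefore implemented by a permutation matrix $R_{p,k}\in M_p^{\otimes k}$ with
\begin{equation}\label{rot}
e^{2\pi ix_p}R_{p,k}=e^{2\pi ip^{-k}}R_{p,k}\,e^{2\pi ix_p}.
\end{equation}

\begin{lem}\label{window}
There are a self-adjoint $x\in\cZ$, elements $V_0=1,V_1,V_2,\dots\in\cZ$ and numbers $\varepsilon_n>0$ with the following property. If $g,g'\in C_c(\RR)$ are supported in a common interval of length less than $\varepsilon_n$, then
$$g(x)V_j^*V_k\,g'(x)=\delta_{jk}\,(gg')(x)\qquad(0\leqslant j,k<n).$$
\end{lem}

\begin{proof}
By (Z5) we may work in $Z_{2^\infty,3^\infty}$. Choose continuous functions $\rho_p,\alpha_p:[0,1]\to[0,1]$ for $p=2,3$ such that
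\begin{itemize}
\item $\rho_2=1$ on $[0,\frac23]$ and $\rho_2(1)=0$;
\item $\rho_3=1$ on $[\frac13,1]$ and $\rho_3(0)=0$;
\item $\alpha_2=0$ on $[\frac23,1]$, $\alpha_3=0$ on $[0,\frac13]$, and $\alpha_2^2+\alpha_3^2=1$.
\end{itemize}
Put $x=\rho_2x_2+\rho_3x_3$ and $u=e^{2\pi ix}$. Put $Y_0=1$, and $Y_\theta=\alpha_pR_{p,k}$ for $\theta=p^{-k}$ with $k\geqslant1$. All these elements satisfy the boundary conditions of $Z_{2^\infty,3^\infty}$. Since $\rho_p=1$ wherever $\alpha_p\neq0$, equation \eqref{rot} gives $uY_\theta=e^{2\pi i\theta}Y_\theta u$. For $k\geqslant1$ we set $V_k=Y_{2^{-k}}+Y_{3^{-k}}$.

For $n\geqslant2$ the numbers $0$, $2^{-k}$ and $3^{-k}$ with $1\leqslant k<n$ are distinct in $\RR/\ZZ$. Let $\varepsilon_n$ be the least distance between two of them, and put $\varepsilon_1=\varepsilon_2$. Given $g$ and $g'$, choose a continuous function $\chi$ on the circle that equals $1$ on the image of their supports and is supported in an arc of length less than $2\pi\varepsilon_n$. Then $g(x)=g(x)\chi(u)$ and $g'(x)=\chi(u)g'(x)$. For distinct $\theta,\theta'$ among the above numbers,
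$$\chi(u)Y_\theta^*Y_{\theta'}\chi(u)=Y_\theta^*Y_{\theta'}\,\chi(e^{2\pi i(\theta'-\theta)}u)\,\chi(u)=0.$$
So only the terms $Y_\theta^*Y_\theta$ contribute to $g(x)V_j^*V_kg'(x)$. They occur when $j=k$, and then their sum is $1$.
\end{proof}

\begin{prop}\label{asym}
There is an asymptotic morphism $\psi$ from $S\otimes\cK$ to $S\otimes\cZ$ such that $\psi\circ k_S$ is represented by a continuous family of $*$-homomorphisms $(\sigma_t)_{t\geqslant1}$. These are homotopic to $f\mapsto f\otimes1$ through homotopies that depend continuously on $t$.
\end{prop}

\begin{proof}
For $t\geqslant1$ and $f\in S$ define an element of $C_0(\RR,\cZ)$ by
$$\psi_t(f\otimes e_{ij})(s)=V_i\,f\big(t(s-x)\big)\,V_j^*.$$
It is bounded and continuous in $t$. The formula defines a $*$-preserving linear map on the union of the algebras $C_0((-n,n))\otimes M_n$. By Lemma \ref{window}, $\psi_t$ is multiplicative on the $n$-th of them as soon as $2n/t<\varepsilon_n$. The induced map to
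$$C_b([1,\infty),S\otimes\cZ)/C_0([1,\infty),S\otimes\cZ)$$
is thus a $*$-homomorphism on each of these algebras. It is contractive, so it extends to $S\otimes\cK$.

Since $V_0=1$, we have $\sigma_t(f)(s)=f(t(s-x))$. The required homotopy sends $f$ to the function $s\mapsto f(t^\lambda(s-\lambda x))$, for $\lambda\in[0,1]$.
\end{proof}

\end{document}
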